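\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}
\usepackage{a4wide}
\usepackage{hyperref}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bb}{\mathbf{b}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\wt}{wt}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{question}[subsubsection]{Question}
\theoremstyle{remark}
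\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{section}

\title{A P\'olya--Carlson theorem for modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that the Fourier expansion of a modular form on a cofinite Fuchsian group differs from an integral power series by a series which has polynomially bounded coefficients and is sufficiently smooth on one arc of the unit circle. We show that the group is then arithmetic, the form is congruence, and the difference is a rational function. In particular, the coefficients of a noncongruence form cannot approach the integers faster than a fixed power of $1/n$. This is a modular analogue of Pisot's theorem on $\lambda\alpha^n$ modulo one, and it makes the unbounded denominators theorem of Calegari, Dimitrov and Tang stable under archimedean perturbation. The new ingredients are a multiplicity estimate for perturbed modular forms and a $p$-adic rank bound for the rotations $q \mapsto \zeta q$.
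\end{abstract}

\maketitle

{\footnotesize \tableofcontents}

\section{Introduction}

Our main result is the following rigidity statement.

\begin{theorem}\label{main}
Let $\Gamma \subset \SL_2(\R)$ be a lattice containing $\left(\begin{smallmatrix} 1&1\\0&1\end{smallmatrix}\right)$, and let $\cF$ be a finite-dimensional space of weakly holomorphic modular forms of weight $k \in \Z$ on $\Gamma$. Fix $\beta \geq 0$ and a nonempty open interval $I \subset \R$. There is an integer $A = A(\cF,\beta,I)$ with the following property.

Let $f = \sum a_n q^n \in \cF$ be nonconstant, where $q = e^{2\pi i \tau}$. Suppose there are complex numbers $b_n = O(n^{\beta})$ such that
\[
a_n - b_n \in \Z \quad \text{for all } n \geq 1, \qquad \text{and} \qquad \sum_{n \geq 1} b_n q^n \ \text{ is of class } C^A \text{ up to } I.
\]
Then $f$ is modular for a congruence subgroup of $\SL_2(\Z)$, the $a_n$ with $n \neq 0$ are rational numbers with bounded denominators, and $\sum b_n q^n$ is a rational function whose finite poles are roots of unity.
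\end{theorem}

Here \emph{weakly holomorphic} means holomorphic on the upper half plane $\HH$ and meromorphic at the cusps. A holomorphic function on $\HH$ is \emph{of class $C^A$ up to $I$} if its derivatives of order at most $A$ extend continuously to $\HH \cup I$. The interval may be as short as one pleases. Informally, if an integral $q$-series has the singularities of a modular form along a single arc, then it is a congruence modular form plus a rational function.

Two special cases concern distribution modulo one. Write $\|a\|$ for the distance from $a \in \CC$ to $\Z$, and $\{a\}$ for the fractional part of $a \in \R$.

\begin{cor}\label{pisot}
There is a constant $A = A(\cF)$ such that every nonconstant $f \in \cF$ with $\|a_n\| = O(n^{-A})$ is a congruence modular form, and has $a_n \in \Z$ for all large $n$.
\end{cor}

\begin{cor}\label{hecke}
Let $f \in \cF$ be nonconstant with real coefficients. Then $\sum_{n \geq 1} \{a_n\} q^n$ has the unit circle as its natural boundary, unless $f$ is a congruence modular form and $\{a_n\}$ is an eventually periodic sequence of rational numbers.
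\end{cor}

These statements join two lines of work. The older one starts with the P\'olya--Carlson theorem~\cite{Carlson}, by which an integral power series on the unit disc is rational once it continues across an arc. Formally this is the excluded case $f=0$ of Theorem~\ref{main}. Pisot~\cite{Pisot} proved that if $\alpha>1$, $\lambda \neq 0$ and $\sum \|\lambda \alpha^n\|^2 < \infty$, then $\alpha$ is what is now called a Pisot number; see also Cantor~\cite{Cantor}. Hecke~\cite{Hecke} proved that $\sum \{n\alpha\}q^n$ has a natural boundary for irrational $\alpha$. Corollaries~\ref{pisot} and~\ref{hecke} are the modular counterparts of these two results.

The second line is the unbounded denominators theorem of Calegari, Dimitrov and Tang~\cite{CDT}. It is the case $b_n = 0$, $\Gamma \subset \SL_2(\Z)$ of Theorem~\ref{main}, and is the closest earlier result. Bost and Charles~\cite{BC} have refined the holonomy bound behind it, and Guo~\cite{Guo} has shown that the denominators of a noncongruence form grow exponentially. For non-arithmetic triangle groups, denominators were studied by hypergeometric methods in~\cite{Wolfart, DGMS, MS}. All of these results measure non-integrality $p$-adically. They do not prevent the coefficients from being exponentially close to integers.

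As an example, let $\lambda$ be Legendre's modular function and take the Fermat curve function $f = (1-\lambda(2\tau))^{1/3}$. Its coefficients lie in $\Z[1/3]$ and have exponentially large denominators, so their non-integrality gives only an exponentially small lower bound on $\|a_n\|$. Corollary~\ref{pisot} gives a constant $A$ such that, for every $\alpha \in \CC^{\times}$, one has $\|\alpha a_n\| > n^{-A}$ infinitely often. The same holds for the Hauptmodul of a non-arithmetic Hecke group, rescaled to have period one. There is also content at level one: if $j = \sum c(n)q^n$, then $\sum \{\alpha c(n)\} q^n$ has a natural boundary for every irrational $\alpha$. Finally, the errors in Theorem~\ref{main} need not be small. The series $\sum n^{s}q^n$ continues analytically off $[1,\infty)$, so no form as above has $a_n \equiv \sqrt{n}$, or $a_n \equiv 1/n$, modulo $\Z$.

We state two limitations at the outset. Theorem~\ref{main} extends the theorem of~\cite{CDT} and does not supersede it, since the last step of our proof quotes it. Also, we fall short of the natural optimum in Corollary~\ref{pisot}, which is the hypothesis $\|a_n\| \to 0$; see Question~\ref{optimal}.

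\subsection{An outline of the argument}
Write $f = g + b$, where $g$ has integer coefficients. The method of~\cite{CDT} needs a single function that is both integral and modular. Here the two properties belong to different functions, and $\Gamma$ is not known to have any Hecke correspondences. What survives is the nonlinear differential equation of $f$, and we use it twice.

\subsubsection{The archimedean step}
Let $\theta = q\, d/dq$. The equation $R(f,\theta f,\theta^2 f,\theta^3 f)=0$ can be read as an equation for $g$ whose coefficients are smooth on an arc. A determinant argument in the style of P\'olya and Carlson turns it into equations over $\Q[q]$ that hold modulo very high powers of $q$. For general integral series such approximate equations need not become exact. We show that here they do, by means of a multiplicity estimate for $g$. That estimate comes from the fact that $f$, magnified near the real axis, keeps returning to a compact family of functions. The outcome is that $\theta^4 b$ is a rational function.

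\subsubsection{The $p$-adic step}
For a root of unity $\zeta$ of $p$-power order and a $p$-integral series $h$, we have
\[
h(\zeta q) = \sum_{j \geq 0} (\zeta-1)^j \binom{\theta}{j} h .
\]
Thus $h(\zeta q)$ is a rapidly converging $p$-adic limit of differential polynomials in $h$. A second determinant shows that, for $h = \theta^4 f$, the rotated series is algebraic over the differential field of $h$. This places a nondiscrete group of translations in the commensurator of $\Gamma$, and Margulis's theorem makes $\Gamma$ arithmetic. We are then in a position to apply~\cite{CDT}.

\begin{remark}[Notation]
We write $\tau = x+iy$, and $\theta = \frac{1}{2\pi i}\frac{d}{d\tau}$ on arbitrary functions of $\tau$. The order of vanishing at $q=0$ is denoted by $\ord$, and the slash action of $\SL_2(\CC)$ is in weight $k$ unless we say otherwise. Implicit constants may depend on $f$ and on the sequence $b_n$. The \emph{exponents} $\kappa, d, W, B, \mu, s$ introduced below are bounded in terms of $\cF$, $\beta$ and $I$ alone.
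\end{remark}

\section{Leading minors and mean growth}\label{prelim}

\subsection{The determinant bound}
Let $F_1,\ldots,F_N \in \CC\llbracket q \rrbracket$ be linearly independent modulo $q^T$. The nonzero elements of their span have exactly $N$ different orders $n_1 < \cdots < n_N < T$. We define the \emph{leading minor} $\Delta(F_1,\ldots,F_N)$ to be the determinant whose $(i,j)$ entry is the coefficient of $q^{n_j}$ in $F_i$.

For a basis of the span with orders $n_1, \ldots, n_N$, this matrix is triangular. Hence the leading minor is nonzero, and it does not change when all the $F_i$ are multiplied by one series with constant term $1$. The following use of that freedom is adapted from~\cite[\S~2.3]{CDT}.

\begin{lemma}\label{minor}
Suppose that $T \geq 2$ and that the $F_i$ converge on $|q|<1$. Let $\psi$ be a continuous real function on the circle $|q| = 1-1/T$, with mean value $m$. If $|F_i| \leq \varepsilon_i e^{\psi}$ on this circle, then
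\[
|\Delta(F_1,\ldots,F_N)| \leq N!\,(4e^{m})^N \, \varepsilon_1 \cdots \varepsilon_N .
\]
\end{lemma}

\begin{proof}
On the disc bounded by the circle, let $\Psi$ be the holomorphic function with $\Psi(0)=m$ whose real part is the Poisson integral of $\psi$. Then $u = e^{m-\Psi}$ has $u(0)=1$. Since $\log|F_i|$ is subharmonic, $|uF_i| \leq \varepsilon_i e^m$ on the disc. As $(1-1/T)^{-T} \leq 4$, Cauchy's inequality bounds the first $T$ coefficients of $uF_i$ by $4\varepsilon_i e^m$. Now expand $\Delta(uF_1,\ldots,uF_N)$.
\end{proof}

\subsection{Horoballs}
Fix a $\Gamma$-invariant family of pairwise disjoint open horoballs at the cusps, whose complement $\HH_0 \subset \HH$ is compact modulo $\Gamma$. The horoball at $\infty$ is $y>Y_0$ for some $Y_0$. The others are Euclidean discs of diameter at most $Y_0$.

\begin{lemma}\label{growth}
There is a constant $\kappa = \kappa(\cF)$ such that, for every $f \in \cF$ and $0<y\leq 1$,
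\[
\int_0^1 \log^+ \max_{0 \leq i \leq 6} |\theta^i f(x+iy)| \, dx \leq \kappa \log(1/y) + O(1).
\]
\end{lemma}

\begin{proof}
Let $\hgt(\tau)$ be the exponential of the hyperbolic distance from $\tau$ to $\HH_0$. The Fourier expansions at the cusps give $\log^+(y^{k/2}|f|) \leq C \hgt + O(1)$, with $C$ depending only on $\cF$. On the disc of radius $y/2$ about $\tau$, the function $\hgt$ varies by a bounded factor. By Cauchy's inequality on that disc, it is enough to prove that $\int_0^1 \hgt(x+iy)\,dx \ll \log(1/y)$ for small $y$.

In a horoball of diameter $\delta$ tangent to $\R$ at $\xi$, we have $\hgt(\tau) = \delta y/((x-\xi)^2+y^2)$. The integral of this expression over $x \in \R$ is $\pi\delta$, and the horoball meets the line at height $y$ only if $\delta>y$. Disjoint horoballs of diameter at least $\delta$ have points of tangency at least $\delta$ apart, so there are at most $1/\delta$ of them modulo $\Z$. Summing over dyadic ranges of $\delta$ finishes the proof.
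\end{proof}

\begin{lemma}\label{magnify}
There is a compact set $\Omega \subset \SL_2(\R)$ with the following property. For every $\xi \in \R$ and $0<y<Y_0$, there are a real number $x = \xi + O(\sqrt{y})$ and an element $\sigma \in \Omega$ such that
\[
(\theta^i f)(x+yw) = y^{-(k+2i)/2}\, \theta^i (f|\sigma)(w) \qquad \text{for all } w \in \HH \text{ and } i \geq 0.
\]
\end{lemma}

\begin{proof}
Each horoball meets the line at height $y$ in an interval of length at most $2\sqrt{Y_0y}$. These intervals are open and disjoint, so they cannot cover a longer segment. Hence $x+iy \in \HH_0$ for some $x = \xi+O(\sqrt y)$. The elements of $\SL_2(\R)$ that send the point $i$ into $\HH_0$ lie in $\Gamma\Omega$ for some compact set $\Omega$. Apply this to the matrix of $w \mapsto x+yw$.
\end{proof}

\section{The differential equation of a modular form}\label{ode}

From now on $f \in \cF$ is nonconstant.

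\subsection{Relations with continuous coefficients}
Mahler~\cite{Mahler} and Nishioka~\cite{Nishioka} showed that automorphic functions satisfy no algebraic differential equation of order less than three. We need a version in which the coefficients are only assumed continuous on a piece of the boundary.

Let $\varphi$ be a holomorphic function on $\HH$. For $\sigma \in \SL_2(\CC)$ with $\sigma(0) \in \HH$, put
\[
\cJ_{\varphi}(\sigma) = \big( \theta^i(\varphi|\sigma)(0) \big)_{i \geq 0}.
\]
Every such $\sigma$ is a product $u_{\tau} v_t m_{\lambda}$, where $\tau \in \HH$ and
\[
u_{\tau} = \begin{pmatrix} 1&\tau\\0&1\end{pmatrix}, \qquad
v_t = \begin{pmatrix} 1&0\\t&1\end{pmatrix}, \qquad
m_{\lambda} = \begin{pmatrix} \lambda&0\\0&\lambda^{-1}\end{pmatrix}.
\]
The vector $\cJ_{\varphi}(u_\tau)$ is $(\varphi(\tau),\theta\varphi(\tau),\ldots)$. Replacing $\sigma$ by $\sigma m_{\lambda}$ multiplies the $i$-th coordinate of $\cJ_\varphi(\sigma)$ by $\lambda^{k+2i}$. Accordingly we give the variable $Y_i$ the weight $k+2i$.

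\begin{lemma}\label{freeze}
Suppose that $\varphi$ is invariant in weight $k$ under a lattice in $\SL_2(\R)$. Let $P(\tau;Y)$ be a polynomial in $Y_0,Y_1,\ldots$ whose coefficients are holomorphic on $\HH$ and continuous on $\HH \cup I$. If $P(\tau;\varphi(\tau),\theta\varphi(\tau),\ldots)=0$ on $\HH$, then every isobaric component $P_w$ of $P$ satisfies
\[
P_w(\tau_0;\cJ_\varphi(\sigma)) = 0 \qquad \text{for all } \tau_0 \in \HH \text{ and all } \sigma \text{ with } \sigma(0) \in \HH.
\]
\end{lemma}

\begin{proof}
It is enough to treat the component of highest weight $w$, since we may then subtract it and repeat. Let $\gamma$ be an element of the lattice with bottom row $(c,c')$, and put $J = c\tau+c'$. Then $u_{\gamma\tau} = \gamma\, u_{\tau} v_{-c/J}\, m_J$. The hypothesis at the point $\gamma\tau$ therefore reads
\begin{equation}\label{translated}
\sum_{w' \leq w} J^{w'} P_{w'}\big(\gamma\tau; \cJ_\varphi(u_\tau v_{-c/J})\big) = 0.
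\end{equation}
Let $\gamma$ run through the positive powers of a hyperbolic element with attracting fixed point $\xi \in I$ and repelling fixed point $\eta \in \R$. Then $\gamma\tau \to \xi$, $|J| \to \infty$ and $-c/J \to 1/(\eta-\tau)$. Dividing~\eqref{translated} by $J^w$ and passing to the limit gives
\[
P_w\big(\xi; \cJ_\varphi(u_\tau v_{1/(\eta-\tau)})\big) = 0 .
\]
Such pairs $(\xi,\eta)$ are dense in $I \times \R$, because the limit set of a lattice is the whole circle~\cite[\S~5.3]{Beardon}. As $\cJ_\varphi(u_\tau v_t)$ is entire in $t$ and $P_w$ is isobaric, we obtain $P_w(\xi;\cJ_\varphi(\sigma))=0$ for all $\xi \in I$ and all $\sigma$. For fixed $\sigma$, the function $P_w(\,\cdot\,;\cJ_\varphi(\sigma))$ is holomorphic on $\HH$ and has zero boundary values on $I$, so it vanishes.
\end{proof}

\begin{cor}\label{independent}
Let $m \geq 0$, and let $\varphi = f|\sigma_0$ with $\sigma_0 \in \SL_2(\R)$. Then $\tau$, $\theta^m\varphi$, $\theta^{m+1}\varphi$ and $\theta^{m+2}\varphi$ are algebraically independent over $\CC$.
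\end{cor}

\begin{proof}
The maps $\cJ_\varphi$ and $\cJ_f$ have the same image. By Lemma~\ref{freeze}, it suffices to show that the projection of this image to the coordinates $m,m+1,m+2$ has nonempty interior.

Consider the map $\sigma \mapsto (\theta^{m+i}(f|\sigma)(\tau))_{0 \leq i \leq 2}$. Up to a nonzero constant, its Jacobian at $\sigma=1$ is the Wronskian of
\[
\theta^m(f'), \qquad \theta^m(2\tau f'+kf), \qquad \theta^m(\tau^2f'+k\tau f).
\]
These are polynomials in $\tau$ with periodic coefficients. Since $\theta^{m+1}f \neq 0$, their degrees are exactly $0$, $1$ and $2$. They are thus linearly independent, and the Wronskian is nonzero at a general $\tau$.
\end{proof}

\subsection{The equation of order three}\label{third}
Let $\cM$ be the field of meromorphic functions on $\HH$. Choose a modular function $X$ for $\Gamma$ having a pole in $\HH$, and let
\[
\cK = \text{the algebraic closure of } \CC(X,\theta X,\theta^2X) \text{ in } \cM .
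\]
The quotient $\{X,\tau\}/(X')^2$, where $\{X,\tau\}$ is the Schwarzian derivative, is a modular function and hence algebraic over $\CC(X)$. So $\cK$ is stable under $\theta$. Likewise $f^2/(\theta X)^k$ is a modular function, so $\cF \subset \cK$. By Corollary~\ref{independent}, the field $\cK$ has transcendence degree three, and any three consecutive derivatives of $f$ form a transcendence basis.

Write $\bff = (f,\theta f,\theta^2f,\theta^3f)$. The ideal of algebraic relations among these four functions is generated by one irreducible polynomial $R \in \CC[Y_0,\ldots,Y_3]$. Let $d$ be its total degree, and write $\partial_i = \partial/\partial Y_i$.

\begin{lemma}\label{Rlemma}
The degree $d$ is bounded in terms of $\cF$. The polynomial $\partial_3R$ is not a linear combination of $R$, $\partial_0R$, $\partial_1R$ and $\partial_2R$.
\end{lemma}

\begin{proof}
The forms in $\cF$ and their first three derivatives span a finite-dimensional subspace of $\cK$. Products of at most $n$ elements of that subspace span a space of dimension $O_{\cF}(n^3)$. This is smaller than $\binom{n+4}{4}$ for large $n$, which bounds $d$.

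In a linear relation of the stated kind, the coefficient of $R$ is zero for reasons of degree. Lemma~\ref{freeze} shows that $R$ is isobaric, so the $\partial_iR$ are isobaric of four distinct weights. The relation would then force $\partial_3R=0$, contradicting the independence of $f$, $\theta f$ and $\theta^2f$.
\end{proof}

\subsection{Two multiplicity estimates}
The first estimate concerns a perturbation of $f$. The degree in the derivatives is fixed, and the degree in $q$ grows. We fix once and for all a compact interval $I_0 \subset I$ of length strictly between $0$ and $1$, and denote by $\mathcal{I}$ the corresponding arc of the circle $|q|=1$.

\begin{proposition}\label{mult1}
Let $d' \geq 1$, and put $W = d'(|k|+4)$ and $B = 8W+12$. Let $b$ be a Laurent series in $q$ with polynomially bounded coefficients, of class $C^{2W+3}$ up to $I$, and let $g = f-b$. If $K$ is large, then every nonzero $S \in \CC[q,Y_0,Y_1,Y_2]$ with $\deg_q S \leq K$ and $\deg_Y S \leq d'$ satisfies
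\[
\ord S(q;g,\theta g,\theta^2 g) \leq K^B .
\]
\end{proposition}

\begin{proof}
Call the series in question $F$. We find a point at which $F$ is not too small, and then apply the Poisson--Jensen inequality.

Regard the coefficients of $S$ as polynomials in $q$. Scale $S$ so that their largest modulus on $\mathcal{I}$ is $1$, attained at $e^{2\pi i\xi}$ with $\xi \in I_0$. The Green function of the complement of an arc is bounded by a constant times the square root of the distance to the arc. By Bernstein's lemma~\cite[\S~5.5]{Ransford}, the coefficients of $S$ are therefore $e^{O(K)}$ on the unit disc, and $O(1)$ within distance $K^{-2}$ of $\mathcal{I}$.

Write
\[
S(q;Y_0-b,\,Y_1-\theta b,\,Y_2-\theta^2b) = \sum_{|\alpha| \leq d'} p_{\alpha}(\tau)Y^{\alpha}.
\]
Translation by a bounded vector has a bounded inverse on polynomials of degree at most $d'$, so $\max_\alpha|p_\alpha(\xi)| \gg 1$. By Cauchy's inequality and the smoothness of $b$, we have $p_\alpha^{(j)} = O(K^{2j})$ for $j \leq 2W+1$ on a closed upper half disc about $\xi$ of radius $\asymp K^{-2}$.

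Put $y = K^{-4W-5}$, and take $x$ and $\sigma$ from Lemma~\ref{magnify}. Since $x-\xi = O(K^{-5/2})$, we still have $\max_\alpha |p_\alpha(x)| \gg 1$. Let $\varphi = f|\sigma$. The weight of each monomial $Y^\alpha$ satisfies $|\wt \alpha| \leq 2W$. Taylor's formula at $x$ gives, for $|w-i| \leq 1/2$,
\[
F(x+yw) = \sum_{|\alpha| \leq d'} \sum_{j \leq 2W} y^{j-\wt(\alpha)/2}\,\frac{p_\alpha^{(j)}(x)}{j!}\, w^j\, (\varphi,\theta\varphi,\theta^2\varphi)^{\alpha}(w) + O\big(y^{-W}(K^2y)^{2W+1}\big).
\]
The error term is $O(K^{-3}y^W)$. In the double sum, some coefficient with $j=0$ is $\gg y^W$.

By Corollary~\ref{independent}, the finitely many functions $w^j(\varphi,\theta\varphi,\theta^2\varphi)^\alpha$ are linearly independent for each $\sigma \in \Omega$. As $\Omega$ is compact, the supremum on $|w-i| \leq 1/2$ of any linear combination of them is at least a fixed multiple of its largest coefficient. Hence, for large $K$, there is a point $\tau_1$ with
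\[
y/2 \leq \operatorname{Im}\tau_1 \leq 3y/2, \qquad |F(\tau_1)| \gg y^W .
\]
In particular $F \neq 0$. Let $n = \ord F$, which we may assume positive. By Lemma~\ref{growth} and the polynomial growth of $b$, the mean of $\log^+|F|$ along $\operatorname{Im}\tau = y/4$ is $O(K)$. The Poisson--Jensen inequality for $F/q^n$ on the corresponding disc gives
\[
\log|F(\tau_1)| \leq -\pi ny/2 + O(K/y).
\]
It follows that $n \ll K/y^2 = K^{B-1}$.
\end{proof}

The second estimate concerns $f$ itself, and lets the degree in the derivatives grow. It is a weak form, valid for any lattice, of Nesterenko's estimate for the Ramanujan functions~\cite{Nesterenko}. The proof is the usual Wronskian argument, as in~\cite{BB}.

\begin{lemma}\label{mult2}
Let $h = \theta^4f$. If $P \in \CC[Y_0,Y_1,Y_2]$ is nonzero and of degree at most $D$, where $D \geq 1$, then $|\ord P(h,\theta h,\theta^2h)| \ll D^4$.
\end{lemma}

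\begin{proof}
Only the upper bound needs proof. Let $\omega = (\theta X)^{|k|}$, which has weight $2|k|$, and let $\Phi = \omega^DP(h,\theta h,\theta^2h)$. Then $\Phi \neq 0$ by Corollary~\ref{independent}. For $\sigma \in \SL_2(\R)$ with bottom row $(c,c')$, differentiation of the slash action gives constants $C_{ij}$, depending only on $k$, with
\[
(\theta^if)(\sigma\tau) = \sum_{j \leq i} C_{ij}\, c^{i-j}(c\tau+c')^{k+i+j}\,\theta^j(f|\sigma)(\tau).
\]
The factor $\omega^D$ clears all negative powers of $c\tau+c'$. Thus $\Phi\circ\sigma$ is given by a fixed polynomial of degree $O(D)$ in $c$, $c'$, $\tau$, $\omega|_{2|k|}\sigma$ and the $\theta^j(f|\sigma)$ with $j \leq 6$.

Taking $\sigma \in \Gamma$, we see that the translates of $\Phi$ span a space of dimension $n \ll D^2$. The group $\Gamma$ acts on this space by matrices that are polynomial in the entries of the group element. Their determinant is $1$, because $\Gamma$ is Zariski dense in $\SL_2$. The Wronskian $\Psi$ of a basis containing $\Phi$ is therefore a nonzero meromorphic function of weight $n(n-1)$ for $\Gamma$.

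The poles of $\Psi$ in $\HH$ lie among those of $X$, and have order $O(n(D+n))$. The description of $\Phi\circ\sigma$ shows that $\Psi$ has a pole of order $O(nD)$ at worst at each cusp, and that $\ord\Psi \geq \ord\Phi - O(nD)$. The valence formula now gives $\ord\Phi \ll n(D+n) \ll D^4$.
\end{proof}

\section{The error term}\label{error}

We now assume the hypotheses of Theorem~\ref{main}, for a value of $A$ to be specified in a moment. Put
\[
g = \sum_{n \geq 1}(a_n-b_n)q^n \in \Z\llbracket q\rrbracket, \qquad b = f-g = \sum_{n \leq 0}a_nq^n + \sum_{n \geq 1}b_nq^n,
\]
and define $\bg$ and $\bb$ in the same way as $\bff$. The goal of this section is the following.

\begin{proposition}\label{rational}
The series $\theta^4b$ belongs to $\Q(q)$.
\end{proposition}

\subsection{The parameters}
Take $W$ and $B$ from Proposition~\ref{mult1} with $d' = 2d^2$. Runge's theorem provides a polynomial $V \in \CC[q]$ with $V(0)=1$, such that $|V| \leq 1/2$ on a neighborhood of the closed arc complementary to $\mathcal{I}$. Choose $v \geq 0$ with $|V| \leq 2^v$ on the unit disc. We set
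\[
M = \binom{d+4}{4}, \qquad \kappa_1 = \kappa+\beta+4, \qquad \mu = 4M\big(1+d\kappa_1(B+1)\big)+1,
\]
\[
\mu_1 = \mu + d(\beta+4)(B+1), \qquad s = \lceil \mu+v\mu_1 \rceil .
\]
Let $A$ be at least $3+\max(2W,s)$ for each of the finitely many values of $d$ allowed by Lemma~\ref{Rlemma}. This choice depends only on $\cF$, $\beta$ and $I$. In the rest of the section, $K$ is a large integer and $T = K^{B+1}$.

\subsection{Approximate equations}

\begin{lemma}\label{approx}
For every large $K$ there is a nonzero $S \in \Q[q,Y_0,\ldots,Y_3]$ with $\deg_qS<4K$ and $\deg_YS \leq d$, such that $\ord S(q;\bg) \geq T$.
\end{lemma}

\begin{proof}
Expand $R(Y+\bb) = \sum_{|\alpha| \leq d}c_\alpha Y^\alpha$, so that
\begin{equation}\label{smoothrelation}
\sum_{|\alpha| \leq d} c_\alpha\,\bg^{\alpha} = 0 .
\end{equation}
The $c_\alpha$ with $|\alpha|=d$ are constants, and we scale $R$ so that one of them, $c_{\alpha_0}$, equals $1$. Each $c_\alpha$ is a Laurent series in $q$, is of class $C^s$ up to $I$, and is $O(y^{-d(\beta+4)})$ for $y \leq 1$.

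We first truncate these coefficients. Fix a smooth function $\chi$ supported in $(-1,1)$ and equal to $1$ near $0$. Write $\chi(u) = \int_{\R}\widehat{\chi}(t)e^{2\pi iut}\,dt$, and put
\[
c_{\alpha,K}(\tau) = \int_{\R}\widehat{\chi}(t)\,c_\alpha(\tau+t/K)\,dt .
\]
This multiplies the $n$-th coefficient of $c_\alpha$ by $\chi(n/K)$. So $c_{\alpha,K}$ is a Laurent polynomial with exponents in $(-K,K)$, and $c_{\alpha_0,K}=1$.

Consider the circle $|q| = 1-1/T$, on which $y \asymp 1/T$. Everywhere on it, $c_{\alpha,K}-c_\alpha = O(T^{d(\beta+4)})$. At the points with $x \in I_0$ we have the better bound $O(K^{-s})$. To see this, note that $\widehat\chi$ has integral $1$ and vanishing moments of every positive order. For a small fixed $\delta>0$, Taylor's formula treats the range $|t| \leq \delta K$. The remaining range contributes less than any power of $K$, because $\widehat\chi$ is a Schwartz function.

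Let $m = \lceil\mu_1\log_2K\rceil$. For large $K$, the polynomial $V^m$ has degree at most $K$. On our circle it is $O(K^{v\mu_1})$ over the arc $\mathcal{I}$, and at most $K^{-\mu_1}$ elsewhere. By the choice of $\mu_1$ and $s$,
\begin{equation}\label{small}
V^m\,(c_{\alpha,K}-c_\alpha) = O(K^{-\mu}) \qquad \text{on all of } |q| = 1-1/T .
\end{equation}

Suppose that the lemma fails for $K$. Then the $N = 4MK$ series
\[
q^j\bg^\alpha \in \Z\llbracket q\rrbracket, \qquad 0 \leq j<4K, \quad |\alpha| \leq d,
\]
are linearly independent modulo $q^T$, and their leading minor $\Delta$ is a nonzero integer. For $K \leq j<2K$, replace $q^j\bg^{\alpha_0}$ by
\[
q^jV^m\sum_\alpha c_{\alpha,K}\,\bg^\alpha = q^j\sum_\alpha V^m(c_{\alpha,K}-c_\alpha)\,\bg^\alpha ,
\]
the equality being~\eqref{smoothrelation}. The left side is a linear combination of the original series. As $V(0) = c_{\alpha_0,K} = 1$, the change of basis is unitriangular and preserves $\Delta$.

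Apply Lemma~\ref{minor} with $\psi = d\log^+\max_{i \leq 3}|\theta^ig|$. By Lemma~\ref{growth}, the mean of $\psi$ is at most $d\kappa_1\log T+O(1)$. By~\eqref{small}, we may take $\varepsilon_i = O(K^{-\mu})$ for the $K$ new series, and $\varepsilon_i = 1$ for the others. Hence
\[
0 \leq \log|\Delta| \leq \Big(4M\big(1+d\kappa_1(B+1)\big)-\mu\Big)K\log K+O(K) = -K\log K+O(K),
\]
which is impossible for large $K$.
\end{proof}

\subsection{A gap principle}

\begin{lemma}\label{exact}
There is a nonzero $S \in \Q[q,Y_0,\ldots,Y_3]$ with $\deg_YS \leq d$ and $S(q;\bg)=0$.
\end{lemma}

\begin{proof}
Factor the polynomial given by Lemma~\ref{approx}. The factors lying in $\Q[q]$ contribute less than $4K$ to the order, and there are at most $d$ other irreducible factors. So for every large $K$ there is an irreducible $S_K$ with
\[
\deg_qS_K<4K, \qquad \deg_YS_K \leq d, \qquad \ord S_K(q;\bg) \geq K^{B+1}/2d .
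\]
By Proposition~\ref{mult1}, $S_K$ involves $Y_3$.

Suppose that $S_K$ and $S_{K+1}$ are not proportional. Their resultant with respect to $Y_3$ is then a nonzero element of $\Q[q,Y_0,Y_1,Y_2]$, of degree $O(K)$ in $q$ and at most $2d^2$ in $Y$. It lies in the ideal $(S_K,S_{K+1})$, so its value at $\bg$ has order at least $K^{B+1}/2d$. Proposition~\ref{mult1} bounds the same order by $O(K^B)$, a contradiction for large $K$.

Thus the $S_K$ are eventually all proportional to one polynomial $S$, and $S(q;\bg)$ has infinite order.
\end{proof}

\subsection{Proof of Proposition~\ref{rational}}
The polynomial $S(q;Y-\bb(\tau))$ has coefficients that are continuous on $\HH \cup I$, and it vanishes at $Y=\bff(\tau)$. By Lemma~\ref{freeze}, it is divisible by $R$ for each fixed $\tau$. Since its degree is at most $d$, we get
\begin{equation}\label{translate}
S(q;Y) = c(\tau)\,R(Y+\bb(\tau))
\end{equation}
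for a holomorphic function $c \not\equiv 0$. Applying $\theta$ to the coefficients gives
\begin{equation}\label{thetaS}
\theta S = \frac{\theta c}{c}\,S+\sum_{i=0}^3(\theta^{i+1}b)\,\partial_iS .
\end{equation}
By~\eqref{translate} and Lemma~\ref{Rlemma}, the polynomial $\partial_3S$ is not in the $\cM$-span of $S$, $\partial_0S$, $\partial_1S$ and $\partial_2S$. All five polynomials have coefficients in $\Q(q)$. Hence some $\Q(q)$-linear form $\ell$ on $\Q(q)[Y]$ takes the value $1$ on $\partial_3S$ and kills the other four. Extending $\ell$ to $\cM[Y]$ and applying it to~\eqref{thetaS}, we find $\theta^4b = \ell(\theta S) \in \Q(q)$. \qed

\section{Rotations and the commensurator}\label{rotations}

Let $h = \theta^4f = \theta^4g+\theta^4b$. By Proposition~\ref{rational}, $h$ has rational coefficients, and there are $\nu \geq 0$ and $Q \in \Z[q]$ such that
\begin{equation}\label{Qh}
Q(0) \neq 0, \qquad q^{\nu}Qh \in \Z\llbracket q\rrbracket .
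\end{equation}
Fix a prime $p \nmid Q(0)$, so that the coefficients of $h$ are $p$-integral. Fix also a root of unity $\zeta \neq 1$ of $p$-power order, and put $h^* = h(\zeta q)$.

\begin{proposition}\label{rotation}
The function $h^*$ lies in $\cK$.
\end{proposition}

The expansion of such a rotation in powers of $\zeta-1$ is familiar from the theory of $p$-adic modular forms; see for instance Howe~\cite{Howe}. We use it here to produce divisibility in a determinant.

\subsection{The rank bound}
Let $\cV_D$ be the $\Q(\zeta)$-span of the monomials of degree at most $D$ in $h$, $\theta h$, $\theta^2h$ and $h^*$. Let $r(D,T)$ be the number of integers less than $T$ that occur as orders of elements of $\cV_D$.

\begin{lemma}\label{rank}
For $2 \leq D \leq T$ we have $r(D,T) \ll (D\log T)^3$. The implicit constant may depend on $\zeta$.
\end{lemma}

\begin{proof}
Write $r = r(D,T)$, and let $U = q^\nu Q(q)^3Q(\zeta q)$. Multiplication by $U$ carries each of $1$, $h$, $\theta h$, $\theta^2h$ and $h^*$ into $\Z[\zeta]\llbracket q\rrbracket$. Choose $r$ monomials whose products with $U^D$ are linearly independent modulo $q^{T+\nu D}$. The leading minor $\Delta$ of these products is a nonzero element of $\Z[\zeta]$.

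The Galois conjugates of $\Delta$ are the leading minors obtained by conjugating $\zeta$. We apply Lemmas~\ref{minor} and~\ref{growth} to each of them, and note that $r \leq T+\nu D$. This gives
\begin{equation}\label{normbound}
\log|\mathrm{N}_{\Q(\zeta)/\Q}\,\Delta| \leq C_1rD\log T
\end{equation}
for a constant $C_1$.

The field generated over $\Q$ by all derivatives of $h$ is finitely generated, of transcendence degree three. Take generators that include $h$, and adjoin the inverse of a common denominator of their derivatives. We obtain a finitely generated $\theta$-stable $\Q$-algebra $\cR$ of dimension three. Let $\cR_n$ be the span of the products of at most $n$ generators of $\cR$. Then $\dim\cR_n \ll n^3$, and $\theta$ raises the index $n$ by a bounded amount.

The series $h^{[j]} = \binom{\theta}{j}h$ therefore lies in $\cR_{O(j+1)}$. It has $p$-integral coefficients, since $\binom{n}{j} \in \Z$ for all $n \in \Z$. With $\varpi = \zeta-1$, we have the $\varpi$-adically convergent expansions
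\[
(h^*)^a = \sum_{j_1,\ldots,j_a \geq 0}\varpi^{j_1+\cdots+j_a}\,h^{[j_1]}\cdots h^{[j_a]} .
\]
Given an integer $J \geq 1$, discard the terms with $j_1+\cdots+j_a \geq J$. This writes each of our $r$ series as $F'+\varpi^JF''$, where $F'$ and $F''$ have $\varpi$-integral coefficients and $F'$ lies in the space $U^D\cR_{O(D+J)}\otimes\Q(\zeta)$. That space has dimension at most $C_2(D+J)^3$.

Suppose that $r \geq 2C_2(D+J)^3$, and expand $\Delta$ multilinearly in its rows. A term with more than $r/2$ rows of type $F'$ vanishes. Hence $\Delta$ has $\varpi$-adic valuation at least $Jr/2$, and its norm has absolute value at least $p^{Jr/2}$. This contradicts~\eqref{normbound} when $J$ is a large enough constant multiple of $D\log T$. For that $J$ we conclude that $r<2C_2(D+J)^3$.
\end{proof}

\subsection{Proof of Proposition~\ref{rotation}}
Suppose that $h^* \notin \cK$. Then $\dim\cV_D = \binom{D+4}{4}$, which by Lemma~\ref{rank} exceeds $r(D,D^5)$ for large $D$. So there is a nonzero $F \in \cV_D$ of order $n \geq D^5$. Put $L = \lceil\log n\rceil^4$ and $D' = DL$.

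The nonzero polynomials of degree at most $D'$ in $h$, $\theta h$ and $\theta^2h$ have $\binom{D'+3}{3}$ different orders. By Lemma~\ref{mult2}, these orders are $O(n^{4/5}L^4)$, and so are less than $n/2$ in absolute value when $D$ is large. Multiplying these polynomials by $1,F,\ldots,F^{L-1}$ produces elements of $\cV_{2D'}$ with $L\binom{D'+3}{3}$ different orders, all less than $n^2$. Lemma~\ref{rank} now gives
\[
L\,(D')^3 \ll r(2D',n^2) \ll (D'\log n)^3 .
\]
This is false for large $D$, by the definition of $L$. \qed

\subsection{From algebraicity to commensurability}
The next lemma is a case of the Ax--Lindemann principle with derivatives; compare Casale, Freitag and Nagloo~\cite{CFN}. We give a direct proof.

\begin{lemma}\label{commensurate}
Let $t \in \R$. If $X(\tau+t) \in \cK$, then $u_t^{-1}\Gamma u_t$ is commensurable with $\Gamma$.
\end{lemma}

\begin{proof}
Put $Z(\tau) = X(\tau+t)$. Near a general point $\tau_0$, the functions $X$ and $Z$ are holomorphic with nonzero derivatives, and there are holomorphic germs $G$, $G^*$ and $\Phi$ of algebraic functions such that
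\begin{equation}\label{schwarz}
\{X,\tau\} = G(X)(X')^2, \qquad \{Z,\tau\} = G^*(Z)(Z')^2, \qquad Z = \Phi(X,X',X'').
\end{equation}
The nearby solutions of the two Schwarzian equations are $X\circ\sigma$ and $Z\circ\sigma$ respectively, for $\sigma \in \SL_2(\CC)$ close to $1$.

Substitute $\Phi$ in the second equation, and use the first to eliminate the higher derivatives. The result is an algebraic germ in three variables that vanishes along $(X,X',X'')$. These three functions are algebraically independent, so the germ is zero. Consequently
\begin{equation}\label{deformed}
\Phi\big(X\circ\sigma,(X\circ\sigma)',(X\circ\sigma)''\big) = Z\circ\rho(\sigma)
\end{equation}
near $\tau_0$, where $\rho(\sigma) \in \SL_2(\CC)$ depends holomorphically on $\sigma$ and $\rho(1)=1$.

We claim that $\sigma^{-1}\HH \subset \rho(\sigma)^{-1}\HH$. We may assume that the leading coefficient of the minimal polynomial of $\Phi$ is nonzero at the base point. Then~\eqref{deformed} makes $Z\circ\rho(\sigma)$ a root of a monic polynomial whose coefficients are meromorphic on the disc $\sigma^{-1}\HH$. This identity holds on the whole intersection of the two discs, which is connected. If the claim failed, an arc of the boundary of $\rho(\sigma)^{-1}\HH$ would lie in $\sigma^{-1}\HH$, and $Z\circ\rho(\sigma)$ would be bounded near a general point of that arc. But the poles of $Z$ accumulate at every boundary point of $\HH$. The claim follows.

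So $\rho(\sigma)\sigma^{-1}$ maps $\HH$ into itself. For $\xi \in \{-1,0,1\}$, the holomorphic function $\sigma \mapsto \rho(\sigma)\sigma^{-1}(\xi)$ has nonnegative imaginary part and is real at $\sigma=1$. It is constant by the open mapping theorem, and therefore $\rho(\sigma)=\sigma$.

Evaluating~\eqref{deformed} at $\tau_0$ now shows that $\Phi$ depends only on its first variable. Thus $Z$ is algebraic over $\CC(X)$, and a subgroup of finite index in $\Gamma$ fixes $Z$. The stabilizer of $Z$ in $\SL_2(\R)$ is discrete and also contains the lattice $u_t^{-1}\Gamma u_t$. This proves the lemma.
\end{proof}

\begin{proposition}\label{arithmetic}
The group $\Gamma$ is commensurable with $\SL_2(\Z)$.
\end{proposition}

\begin{proof}
The function $X$ is algebraic over $\cK_0 = \CC(h,\theta h,\theta^2h)$. Proposition~\ref{rotation} therefore gives $X(\tau+t) \in \cK$ for all $t \in \Z[1/p]$. By Lemma~\ref{commensurate}, the commensurator of $\Gamma$ is not discrete.

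Margulis's criterion states that a lattice in $\SL_2(\R)$ of infinite index in its commensurator is arithmetic. A noncocompact arithmetic lattice in $\SL_2(\R)$ is commensurable with a conjugate of $\SL_2(\Z)$. For both facts see~\cite[Chapter~IX]{Margulis} and~\cite[\S\S~6.1, 16.3]{Morris}. Since $\infty$ is a cusp of $\Gamma$, the conjugating map may be taken of the form $\tau \mapsto a(\tau+t)$. Since $u_1 \in \Gamma$, the number $a$ is rational, and so may be taken to be $1$. Thus $\Gamma$ is commensurable with $\Gamma_t = u_t^{-1}\SL_2(\Z)u_t$, and it remains to prove that $t \in \Q$.

Let $z = e^{2\pi it}$, and view $j$ as a series in $q$. Then $j(zq)$ is algebraic over $\cK_0$. Because $h$ has rational coefficients, $\cK_0$ is stable under the coefficientwise action of $\mathrm{Aut}(\CC)$. Hence $j(z'q)$ is algebraic over $\cK_0$ for every image $z'$ of $z$ under $\mathrm{Aut}(\CC)$.

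If $|z'|>1$, it follows that $j(z'q)$ is bounded near a general point of the circle $|q| = 1/|z'|$, which is false. So $|z'| \leq 1$ for every $z'$, and in particular $z$ is algebraic. As $z^{-1} = \bar z$ is a conjugate of $z$, every conjugate has the form $z' = e^{2\pi it'}$ with $t'$ real.

Now apply Lemma~\ref{commensurate} to the lattice $\Gamma_t$ and its modular function $1/j(zq)$, which defines the same field $\cK$. It shows that $u_{t'-t}$ commensurates $\SL_2(\Z)$. This translation then preserves the set of cusps, so $t'-t \in \Q$. All the ratios $z'/z$ are thus roots of unity, and some power of $z$ is a rational number of absolute value $1$. Hence $t \in \Q$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

By Proposition~\ref{arithmetic}, $f$ is modular for a subgroup of finite index in $\SL_2(\Z)$. It remains to bound its denominators. In this section $\Delta$ is the discriminant cusp form, $E_2$, $E_4$ and $E_6$ are the normalized Eisenstein series, and $\Z(\!(q)\!) = \Z\llbracket q\rrbracket[1/q]$.

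\subsection{The coefficients are rational}
Since $h = \sum n^4a_nq^n$ has rational coefficients, $a_n \in \Q$ for $n \neq 0$. If $k=0$, we subtract $a_0$ from $f$, which does not affect the conclusions.

Suppose that $k \neq 0$. The form $f$ is a root of a monic polynomial whose successive coefficients are weakly holomorphic forms of level one and weights $k,2k,\ldots$. For $\iota \in \mathrm{Aut}(\CC)$, the series $\iota f = f+(\iota a_0-a_0)$ is a root of another such polynomial, so it has a finite orbit under $\SL_2(\Z)$. The constant $\iota a_0-a_0$ is then modular of nonzero weight, and must vanish. In either case we may now assume that every $a_n$ is rational.

The function $f^{12}/\Delta^k$ is algebraic over $\Q(1/j)$, and $\Z\llbracket 1/j\rrbracket = \Z\llbracket q\rrbracket$. Eisenstein's theorem on algebraic power series, followed by the binomial expansion of a twelfth root, gives an integer $N_0 \geq 1$ with
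\begin{equation}\label{eisenstein}
a_n \in \Z[1/N_0] \qquad \text{for all } n.
\end{equation}

\subsection{The denominators are bounded}
The derivative $h$ is a polynomial in $E_2$ whose coefficients are weakly holomorphic modular forms on a subgroup of finite index. Hence $h$ is integral over $\CC[E_2,E_4,E_6,\Delta^{-1}]$. Applying a $\Q$-linear retraction $\CC \to \Q$ to the coefficients of a monic equation, we see that $h$ is integral over $\Q[E_2,E_4,E_6,\Delta^{-1}]$.

So $N_1h$ is integral over $\Z(\!(q)\!)$ for some integer $N_1 \geq 1$. By~\eqref{Qh}, it also lies in the fraction field of that ring. Since $\Z\llbracket q\rrbracket$ is a unique factorization domain, $N_1h \in \Z(\!(q)\!)$.

It follows that $N_1\sum_{n \geq 1}n^4b_nq^n$ has integer coefficients. It converges on the unit disc, and it is a rational function by Proposition~\ref{rational}. By the classical lemmas of Fatou and Kronecker, its finite poles are roots of unity. Hence there are an integer $m \geq 1$ and polynomials $P_a \in \Q[x]$ such that
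\[
b_n = P_a(n)/n^4 \qquad \text{for all large } n \equiv a \pmod m.
\]
Suppose that some $P_a$ equals $x^jP^*$ with $j<4$ and $P^*(0) \neq 0$. Choose a large prime $\ell$, and a large $n \equiv a \pmod m$ divisible by $\ell$. Then $\ell$ divides the denominator of $b_n$, contrary to~\eqref{eisenstein}.

So on each residue class modulo $m$, the sequence $b_n$ is eventually a polynomial in $n$ with rational coefficients. This proves the assertion about $\sum b_nq^n$, and shows that the $a_n$ have bounded denominators.

\subsection{The form is congruence}
The theorem of Calegari, Dimitrov and Tang~\cite[Theorem~1.0.1]{CDT} says that a weakly holomorphic modular form of integral weight on a finite index subgroup of $\SL_2(\Z)$, whose expansion lies in $\Z\llbracket q\rrbracket$, is modular for a congruence subgroup. It applies to $N\Delta^Nf$ for a suitable integer $N \geq 1$. Dividing by $N\Delta^N$ completes the proof of Theorem~\ref{main}. \qed

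\begin{proof}[Proof of Corollaries~\ref{pisot} and~\ref{hecke}]
For the first, take $\beta=0$ and $I=\R$, and increase $A$ by $2$. Let $b_n$ be the difference between $a_n$ and a nearest integer. Then $\sum b_nq^n$ has the required smoothness. The theorem shows that $f$ is congruence, and that $b_n$ is eventually polynomial on residue classes. Since $b_n \to 0$, it is eventually zero.

For the second, take $b_n = \{a_n\}$. If the series continues analytically across an arc, then it is of class $C^A$ there for every $A$, and the theorem applies. A bounded sequence that is eventually polynomial on residue classes is eventually periodic.
\end{proof}

\section{Two open questions}

The exponent $A$ produced in \S~\ref{error} is large, and we have not tried to reduce it. In Lemma~\ref{approx}, both the gain from smoothness and the loss from the growth of $f$ are powers of $K$. Some positive threshold is therefore built into the method.

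\begin{question}\label{optimal}
Does Corollary~\ref{pisot} hold under the sole hypothesis that $\|a_n\| \to 0$, or that $\sum\|a_n\|^2<\infty$?
\end{question}

For the sequences $\lambda\alpha^n$, the second hypothesis is the one in Pisot's theorem, and the first is a long-standing open problem.

The polynomial bound on the errors $b_n$ enters in both Proposition~\ref{mult1} and Lemma~\ref{approx}. The P\'olya--Carlson theorem needs no such bound, but asks for analytic continuation in place of smoothness.

\begin{question}
Let $g \in \Z\llbracket q\rrbracket$ converge on the unit disc, with no condition on its growth. Let $f$ be a nonconstant weakly holomorphic modular form on $\Gamma$, and suppose that $f-g$ continues analytically across an arc. Must $f$ be a congruence form?
\end{question}

\end{document}
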